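\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\Jar}{J^{\mathrm{ar}}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[]{LOCAL LANGLANDS CORRESPONDENCE AND GODEMENT--JACQUET THEORY FOR THE TWISTED EXTERIOR AND SYMMETRIC SQUARE FACTORS OF $\mathrm{GL}_m(D)$}
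\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-Archimedean local field. D. She proved that the local Langlands correspondence for $\GL_n(F)$ matches the twisted symmetric and exterior square L- and $\epsilon$-factors of the Langlands-Shahidi method with the Artin factors. These analytic factors come from Whittaker models, and they reach the other representations only by definition. In this paper we write down an explicit invariant distribution for each of the two squares. It yields a Fourier transform, a Schwartz space and zeta integrals of matrix coefficients, as predicted by Braverman and Kazhdan. We prove that the greatest common divisor of the zeta integrals and the factor in their functional equation are the Artin L- and $\epsilon$-factors. This holds for every irreducible representation of $\GL_n(F)$ and, in characteristic zero, of every inner form $\GL_m(D)$. We first prove the result for every representation of $\GL_n(\C)$ of positive degree, with a kernel defined spectrally. Then we identify this kernel with the explicit one for the two squares.
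\end{abstract}

\maketitle

\section{INTRODUCTION}

The local Langlands correspondence (LLC) attaches an $n$-dimensional Frobenius semisimple Weil-Deligne representation $\rho=\rho(\pi)$ to each irreducible admissible representation $\pi$ of $\GL_n(F)$ ([22], [14], [15]). Through the Jacquet-Langlands correspondence [9] it extends to the inner forms $\GL_m(D)$. Given a representation $r$ of $\GL_n(\C)$ and a character $\eta$ of $F^\times$, one wants to construct factors $L(s,\pi,r\otimes\eta)$ and $\epsilon(s,\pi,r\otimes\eta,\psi)$ by analysis on the group, and to show that they are the Artin factors of $r\circ\rho\otimes\eta$.

For $r=\Sym^2$ and $r=\wedge^2$ the Langlands-Shahidi method [26] gives such factors on $\GL_n(F)$. J.W. Cogdell, F. Shahidi and T.-L. Tsai [7] identified them with the Artin factors for $\eta=1$, and G. Henniart [16] found a second proof. D. She [29] proved the equality for all $\eta$. In positive characteristic it is due to R. Ganapathy and L. Lomel\'i [10]. See [12] for Langlands-Shahidi factors in families, and [25], [32] for the factors defined by Rankin-Selberg integrals.

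All of these constructions start from Whittaker models. The Langlands-Shahidi L-factor of a non-tempered representation is defined through the Langlands classification, and the method gives no factors when $D\neq F$. For the standard representation the theory of R. Godement and H. Jacquet ([13], [17]) has neither restriction: one Fourier transform and one Schwartz space produce the factors of all representations of $\GL_m(D)$. A. Braverman and D. Kazhdan [4] and B.C. Ng\^o [24] conjectured that there is such a theory for every $r$, and asked for an explicit formula for its kernel. Z. Luo and Ng\^o [23] gave formulas for $\GL_2$.

In Section 2 we will write down a kernel for the twisted symmetric and exterior squares, for all $n$. From the kernel alone we define a Fourier transform $\cF$, a Schwartz space $\cS_{r,\eta}$, and zeta integrals of matrix coefficients. The definitions use neither LLC nor any classification of representations. We will prove:

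\begin{thm}
Let $F$ be a non-Archimedean local field and $G=\GL_m(D)$ an inner form of $\GL_n(F)$, with $F$ of characteristic zero if $D\neq F$. Let $r=\Sym^2$, or $r=\wedge^2$ with $n\ge2$, and let $\eta$ be a unitary character of $F^\times$.

(1) $\cF$ extends to a unitary operator on $L^2(G)$. The space $\cS_{r,\eta}$ contains $C_c^\infty(G)$, and $\cF$ maps it onto $\cS_{r,\eta^\vee}$.

(2) Let $\pi$ be any irreducible admissible representation of $G$ and $\rho=\rho(\pi)$. The zeta integrals of $\pi$ converge absolutely for $\re s\gg0$ and are rational. They have a greatest common divisor $L(s,\pi,r\otimes\eta)$ and satisfy a functional equation with a factor $\epsilon(s,\pi,r\otimes\eta,\psi)$. Moreover
$$L(s,\pi,r\otimes\eta)=L(s,r\circ\rho\otimes\eta),$$
$$\epsilon(s,\pi,r\otimes\eta,\psi)=\epsilon(s,r\circ\rho\otimes\eta,\psi).$$
\end{thm}

Here $\eta^\vee=\eta^{-1}$. A general character is reduced to a unitary one by a shift of $s$.

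Only the formula for the kernel is special to the two squares. For any $r$ the Artin $\gamma$-factors define a distribution through the Bernstein center, which we call the arithmetic kernel (Section 3).

\begin{thm}
Let $r$ be any algebraic representation of $\GL_n(\C)$ on which the center acts by $z\mapsto z^d$ with $d>0$. Let $\eta$ be any finite dimensional unitary representation of the Weil group $W_F$. Then (1) and (2) of Theorem 1.1 hold for the arithmetic kernel.
\end{thm}

The equality of L-factors is not a formal consequence of the definition of this kernel, because $\gamma$-factors forget the monodromy operator. For instance, the trivial and the Steinberg representations of $\GL_2(F)$ have the same $\gamma$-factors. Their symmetric square L-factors are $\zeta_F(s-1)\zeta_F(s)\zeta_F(s+1)$ and $\zeta_F(s+1)$. Spectral constructions of Fourier transforms and Schwartz spaces are due to L. Lafforgue [21] and to J. Getz et al. [11], and Proposition 3.3 shows that our space is of their kind. To our knowledge it was not known, beyond the standard representation, that such a space attains the full L-factor of every Langlands quotient. We obtain the required test functions by lifting elements of the Bernstein centers of Levi subgroups to $G$.

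Theorem 1.1 then reduces to the equality of the explicit and the arithmetic kernels. Shahidi ([27], [28]) expressed local coefficients through a distribution which acts on Whittaker functions, and which is invariant only under a maximal unipotent subgroup. We compute it for the $\GSpin$ groups, including the case that is not self-associate. We then pass to an invariant distribution by Fourier inversion on the mirabolic subgroup. The theorem of [29] and [10] is an input at this point, for the $\gamma$-factors of generic representations of $\GL_n(F)$.

For general $r$ we have no formula for the kernel that avoids LLC. We also do not treat the other parts of the conjectures in [4] and [24], namely the description of $\cS_{r,\eta}$ by a sheaf on a monoid and the Poisson summation formula.

\section{TWISTED SYMMETRIC AND EXTERIOR SQUARE L- AND $\epsilon$-FACTORS}

Let $q$ be the cardinality of the residue field of $F$. Fix a non-trivial additive character $\psi$ and give $F$ the self-dual measure. On $G=\GL_m(D)$ put $\nu=|\mathrm{Nrd}|$ and $G_l=\{g:\nu(g)=q^{-l}\}$. Let $\cH=C_c^\infty(G)$. For a function $f$ on $G$ let $f^\vee(g)=f(g^{-1})$ and $f_l=f\cdot 1_{G_l}$. We use the same notation for distributions.

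Let $U_k\subset\GL_k(F)$ be the upper triangular unipotent subgroup, and $\psi(u)=\psi(\sum u_{i,i+1})$. We use the measures $\prod du_{ij}$ on $U_k$ and $|\det g|^{-k}\prod dg_{ij}$ on $\GL_k(F)$. We embed $\GL_{n-1}$ in the upper left corner of $\GL_n$.

\subsection{THE KERNEL}
Let $w_n$ be the matrix with $w_ne_j=(-1)^{j-1}e_{n+1-j}$. For $r=\wedge^2$, let $Y$ be the space of alternating $n\times n$ matrices $y=X$, and put
$$b(y)=X_{n-1,n},\qquad c=n-1.$$
For $r=\Sym^2$, let $Y$ be the space of pairs $y=(X,v)$ with $X$ alternating and $v\in F^n$ a column, and put
$$b(y)=v_n,\qquad c=n.$$
Define a matrix $g(y)$ and a square root $a(y)$ of $\det g(y)$ as follows:
$$\renewcommand{\arraystretch}{1.5}
\begin{array}{l|c|c}
 & g(y) & a(y)\\ \hline
\wedge^2,\ n\text{ even} & Xw_n & \Pf X\\
\wedge^2,\ n\text{ odd} & X^\flat w_n & \Pf\,(X_{ij})_{i,j<n}\\
\Sym^2,\ n\text{ even} & (v\,{}^tv-X)w_n & \Pf X\\
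\Sym^2,\ n\text{ odd} & (v\,{}^tv-X)w_n & \Pf\left(\begin{smallmatrix}X&v\\-{}^tv&0\end{smallmatrix}\right)
\end{array}$$
Here $X^\flat$ is $X$ with its last column replaced by $e_n$, and $\Pf\left(\begin{smallmatrix}0&x\\-x&0\end{smallmatrix}\right)=x$. Let $dy$ be the product of the measures on the coordinates $X_{ij}$ ($i<j$) and $v_i$. Let $Y_k\subset Y$ be given by
$$|X_{ij}|\le q^{k(2c+2-i-j)},\qquad |v_i|\le q^{k(n+1-i)}.$$
For $f\in C_c^\infty(\GL_n(F))$ and $p\in\GL_{n-1}(F)$ put
$$W_{f,p}(x)=\int_{U_n}f(p^{-1}uxp)\psi(u)\,du.$$
The kernel on $\GL_n(F)$ is the distribution
\begin{equation}
J(f)=\int_{U_{n-1}\backslash\GL_{n-1}(F)}\Big(\lim_{k\to\infty}\int_{Y_k}W_{f,p}(g(y))\,\frac{|a(y)|^{\frac12-c}}{\eta(a(y))}\,\psi(b(y))\,dy\Big)dp,
\end{equation}
where the set $a(y)=0$ is omitted. We will see that the limit is stationary, that the outer integral converges absolutely, and that $J$ is invariant under conjugation.

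For example, let $n=2$, $r=\Sym^2$ and $\mathrm{char}\,F\ne2$. A change of variables shows that on the regular semisimple elements $J$ is given by the function
$$|2|^{-1}\sum_{x^2=\det g}\eta(x)^{-1}|x|^{3/2}\ \mathrm{p.v.}\!\int_F\psi\Big(v+\frac{\tr g+2x}{v^2}\Big)\frac{dv}{|v|^3}.$$

Now let $D\ne F$, and give $G$ the Haar measure compatible with that of $\GL_n(F)$ in the sense of [20]. By [9], each $f\in\cH$ has a transfer $f^*\in C_c^\infty(\GL_n(F))$. This is a function with the same orbital integrals as $f$ on the regular semisimple classes that come from $G$, and with zero orbital integrals on the other regular semisimple classes. We put
\begin{equation}
J(f)=(-1)^{n-m}J(f^*).
\end{equation}

\subsection{THE ANALYTIC FACTORS}
The following definitions apply to the kernel above with $d=2$, and also to the arithmetic kernel of Theorem 1.2. The Fourier transform of $f\in\cH$ is
$$\cF f(g)=J\big(x\mapsto f(g^{-1}x)\big).$$
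It will be shown to extend to $L^2(G)$. Let $\cA^+$ be the space of functions on $G$ which are bi-invariant under some compact open subgroup, and whose support meets each set $\{\nu\ge C\}$, $C>0$, in a compact set. Let $\cA^-=\{f^\vee:f\in\cA^+\}$. Then $\cA^+\cap\cA^-=\cH$.

\begin{definition}
The Schwartz space is $\cS_{r,\eta}=\{f\in\cA^+\cap L^2(G):\cF f\in\cA^+\}$.
\end{definition}

This imitates the description of $C_c^\infty(F)$ as the space of $f\in L^2(F)$ such that $f$ and $\hat f$ have bounded support. For $f\in\cS_{r,\eta}$ and a matrix coefficient $\varphi$ of $\pi$ put
$$Z(s,f,\varphi)=\int_Gf(g)\varphi(g)\nu(g)^{(s-\frac12)/d}\,dg.$$
We define $L(s,\pi,r\otimes\eta)$ to be the function $P(q^{-s/d})^{-1}$, with $P$ a polynomial and $P(0)=1$, such that these integrals span $L(s,\pi,r\otimes\eta)\C[q^{\pm s/d}]$. We define the $\epsilon$-factor by
\begin{equation}
\frac{Z(1-s,\cF f,\varphi^\vee)}{L(1-s,\pi^\vee,r\otimes\eta^\vee)}=\epsilon(s,\pi,r\otimes\eta,\psi)\frac{Z(s,f,\varphi)}{L(s,\pi,r\otimes\eta)}.
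\end{equation}
The existence of both factors is part of the theorems.

\section{THE ARITHMETIC KERNEL}

In Sections 3 and 4, $r$, $d$ and $\eta$ are as in Theorem 1.2. Put
$$V(\pi)=r\circ\rho(\pi)\otimes\eta,\qquad \pi_s=\pi\otimes\nu^{(s-\frac12)/d},\qquad \tau=q^{-(s-\frac12)/d}.$$
Then $V(\pi_s)=V(\pi)\otimes|\cdot|^{s-\frac12}$, and $V(\pi)^\vee=r\circ\rho(\pi^\vee)\otimes\eta^\vee$.

We recall some facts from [8]. For a Weil-Deligne representation $V$ we have $L(s,V)=\det(1-q^{-s}\Phi)^{-1}$, where $\Phi$ is the Frobenius on the inertia invariants in the kernel of the monodromy. The factor
$$\gamma(s,V,\psi)=\epsilon(s,V,\psi)L(1-s,V^\vee)/L(s,V)$$
depends only on the semisimplification $V^{ss}$, and $\gamma(s,V,\psi)\gamma(1-s,V^\vee,\psi^{-1})=1$. If $V$ is tempered, then $L(s,V)$ has no pole for $\re s>0$, and $|\gamma(\half,V,\psi)|=1$.

By a \emph{family} we mean the normalized induced representations
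$$I_u=\delta_1\nu^{u_1}\times\cdots\times\delta_t\nu^{u_t},\qquad u\in\C^t,$$
for fixed unitary square integrable $\delta_i$, realized on a space independent of $u$. Put $\rho_u=\bigoplus\rho(\delta_i)|\cdot|^{u_i}$ and $V_u=r\circ\rho_u\otimes\eta$. Each irreducible $\pi$ is a quotient of some $I_u$ with $\rho(\pi)=\rho_u$. For imaginary $u$, $V_u$ is tempered. A function of $u$ is \emph{regular} if it is a Laurent polynomial in the $q^{-u_i}$.

The Plancherel formula [31] expresses $\|f\|_2^2$ as a sum over families of integrals of $\|I_u(f)\|_{HS}^2$ over imaginary $u$ modulo periods. The densities are continuous and almost everywhere positive. Only finitely many families have non-zero vectors fixed by a given compact open subgroup.

The Bernstein center $\fz(G)$ is the ring of regular functions on the variety of cuspidal supports, and also a ring of invariant distributions [2]. It acts on each $I_u$ by scalars. If $e_K$ is the idempotent of a compact open subgroup $K$ and $z\in\fz(G)$, then $z*e_K\in\cH$. Hence $\fz(G)$ acts by convolution on $\cA^\pm$ and on the $K$-bi-invariant functions in $L^2(G)$. We say that $z$ has degree $l$ if it is supported on $G_l$, or equivalently if $z(\pi_s)=\tau^lz(\pi)$.

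The representation $V(\pi)^{ss}$ depends only on the cuspidal support of $\pi$, and varies algebraically with it. So there are $Q,Q',E\in\fz(G)$ such that
$$Q(\pi_s)=L(s,V(\pi)^{ss})^{-1},\quad Q'(\pi_s)=L(1-s,V(\pi)^{ss,\vee})^{-1},\quad E(\pi_s)=\epsilon(s,V(\pi)^{ss},\psi).$$
Here $E$ is a unit. The element $Q-1$ involves only positive degrees, and $Q'-1$ only negative degrees. By the geometric series, $Q$ is invertible on $\cA^+$ and $Q'$ is invertible on $\cA^-$. Let
$$\Gamma=EQ\sum_{j\ge0}(1-Q')^j=\sum_l\Gamma_l,$$
where $\Gamma_l\in\fz(G)$ has degree $l$. The \emph{arithmetic kernel} is the invariant distribution $\Jar=\Gamma^\vee$. It is characterized by
\begin{equation}
\sum_l\Jar_l(\pi)\tau^l=\gamma(1-s,V(\pi^\vee),\psi),\qquad\re s\gg0.
\end{equation}

\begin{proposition}(\textbf{Equality of kernels})
In the situation of Theorem 1.1, the formulas (2.1) and (2.2) are well defined, and $J=\Jar$.
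\end{proposition}

This will be proved in Sections 5 and 6. Until then $\cF$ and $\cS_{r,\eta}$ refer to $\Jar$. It is convenient to use the operator $Tf=(\cF f)^\vee=\Gamma*f$, which maps $\cH$ to $\cA^-$. For $f\in\cA^\pm$ we write $Z(s,f,\pi)=\sum_l\pi(f_l)\tau^l$.

\begin{proposition}(\textbf{Unitarity})
$\cF$ extends to a unitary operator on $L^2(G)$. Its inverse is the transform attached to $(r,\eta^\vee,\psi^{-1})$.
\end{proposition}
\begin{proof}
For $f\in\cH$ we have $Z(s,Tf,I_u)=\gamma(s,V_u,\psi)Z(s,f,I_u)$ when $\re s\ll0$. For imaginary $u$ the right side is holomorphic for $\re s<1$ and continuous in $u$. By Cauchy's estimates, $I_u((Tf)_l)$ decays geometrically as $l\to-\infty$, uniformly in $u$. Therefore $Tf\in L^2(G)$, and $T$ multiplies the Plancherel transform by $\gamma(\half,V_u,\psi)$. Both assertions now follow from the properties of $\gamma$ recalled above.
\end{proof}

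For each family put
$$\Delta(u)=Q(I_u)L(\half,V_u).$$
This is the determinant of $1-q^{-1/2}\Phi$ on a quotient of the inertia invariants of $V_u$. So $\Delta$ is regular, and it tends to $1$ along each line $u+(x,\dots,x)$ as $\re x\to\infty$. Let $\fa$ be the two-sided ideal of all $h\in\cH$ such that $I_u(h)/\Delta(u)$ is regular on every family.

\begin{proposition}(\textbf{Spectral description of the Schwartz space})
We have $\cS_{r,\eta}=Q^{-1}\fa$ in $\cA^+$. If $f=Q^{-1}h$ with $h\in\fa$, then $Tf=EQ'^{-1}h$ in $\cA^-$.
\end{proposition}
\begin{proof}
For any $h\in\cH$ put $f=Q^{-1}h\in\cA^+$ and $f'=EQ'^{-1}h\in\cA^-$. Their zeta series are rational, and
\begin{equation}
R(s,u):=\frac{Z(s,f,I_u)}{L(s,V_u)}=\frac{Z(s,f',I_u)}{\epsilon(s,V_u,\psi)L(1-s,V_u^\vee)}=\frac{I_{u'}(h)}{\Delta(u')},
\end{equation}
where $u'_i=u_i+(s-\half)/d$.

Suppose that $h\in\fa$, so that $R$ is regular. For imaginary $u$, $Z(s,f,I_u)$ is then holomorphic for $\re s>0$, and $Z(s,f',I_u)$ is holomorphic for $\re s<1$. As in Proposition 3.2, $f$ and $f'$ lie in $L^2(G)$, and their Plancherel transforms are the values at $s=\half$. By (3.2), $f'=Tf$. Hence $f\in\cS_{r,\eta}$.

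Conversely let $f\in\cS_{r,\eta}$. The identity $Q'Tf=EQf$ holds on $\cH$, so it holds for $f$ by continuity. Its left side lies in $\cA^-$ and its right side in $\cA^+$. Therefore $h=Qf$ lies in $\cH$, and $Tf=f'$ in the notation above.

Since $\sum_l\|f_l\|_2^2<\infty$, the Plancherel formula gives $\sum_l\|I_u(f_l)\|_{HS}^2<\infty$ for almost all imaginary $u$. For such $u$ the rational function $Z(s,f,I_u)$ has no pole with $\re s\ge\half$. In the same way, for almost all imaginary $u$, $Z(s,f',I_u)$ has no pole with $\re s\le\half$. By (3.2), $R(s,u)$ is a Laurent polynomial in $\tau$ for almost all imaginary $u$.

Expand $R=\sum_lR_l(u)\tau^l$ in increasing powers of $\tau$. Each $R_l$ is regular. There is an $l_0$ such that all $R_l$ with $l>l_0$ vanish on a set of imaginary $u$ of positive measure. Hence they vanish identically, and $h\in\fa$.
\end{proof}

Since $Q(I_u)/\Delta(u)$ is regular, we have $Q\cH\subset\fa$, and so $\cH\subset\cS_{r,\eta}$. If $D=F$, then $\fa$ contains the idempotent of $\GL_n(\mathcal{O}_F)$, because $\Delta=1$ on the unramified principal series. So $\cS_{r,\eta}$ also contains the basic function of [4] and [24].

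\section{PROOF OF THE MAIN THEOREM}

We will prove Theorem 1.2, and deduce Theorem 1.1 by assuming Proposition 3.1. We begin by constructing elements of $\fa$.

Let $P=MN$ be a block upper triangular parabolic subgroup of $G$ with $k$ blocks. Let $\hat P=\hat M\hat N$ be the corresponding block upper triangular subgroup of $\GL_n(\C)$. Write $\pi_N$ for the normalized Jacquet module. Let $K$ be a principal congruence subgroup of $G$.

\begin{lemma}(\textbf{Lifting from a Levi subgroup})
For every smooth representation $\pi$ of $G$ there is a decomposition $\pi^K=\pi_0\oplus\pi_1$ such that $\pi_1$ maps isomorphically onto $(\pi_N)^{K\cap M}$. For each $z\in\fz(M)$ there is $h_z\in e_K\cH e_K$, independent of $\pi$, such that $\pi(h_z)$ is zero on $\pi_0$ and acts as $z$ on $\pi_1$.
\end{lemma}
\begin{proof}
Bernstein's stabilization theorem (see [5]) says that $\pi^K\to(\pi_N)^{K\cap M}$ has a section which is functorial in $\pi$. Compose the projection, the action of $z$, and the section. The result is an endomorphism of the functor $\pi\mapsto\pi^K=\mathrm{Hom}_G(\cH e_K,\pi)$. It is therefore given by an element of $e_K\cH e_K$.
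\end{proof}

Let $r_-$ be a $\hat P$-stable subspace of $r$, and $r_+=r/r_-$. View both as representations of $\hat M$, and define $Q_\pm,Q'_\pm\in\fz(M)$ from $r_\pm\otimes\eta$ as in Section 3. The image of $Q$ in $\fz(M)$ is $Q_-Q_+$.

\begin{lemma}(\textbf{Test functions})
If $z=Q'_-Q_+$, then $h_z\in\fa$.
\end{lemma}
\begin{proof}
We first recall the Jacquet modules of an essentially square integrable $\delta$ ([9], [30]). Each is zero or of the form $\delta^{(1)}\otimes\cdots\otimes\delta^{(k)}$, obtained by cutting the segment of $\delta$ into consecutive pieces with the largest exponents first. The subrepresentations of $\rho(\delta)$ are likewise spanned by the constituents with the largest exponents. So $\rho(\delta)$ has an increasing filtration by Weil-Deligne subrepresentations, with successive quotients $\rho(\delta^{(1)}),\dots,\rho(\delta^{(k)})$.

Fix a family $I_u$. By the geometric lemma, $(I_u)_N$ has a filtration with quotients
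$$\sigma_w(u)=\bigotimes_{j=1}^k\big(\delta_1^{(j)}\nu^{u_1}\times\cdots\times\delta_t^{(j)}\nu^{u_t}\big).$$
These are indexed by the matrices $w=(m_{ij})$ of sizes of the pieces $\delta_i^{(j)}$, where empty pieces are allowed. Any $\zeta\in\fz(M)$ acts on $\sigma_w(u)$ by a scalar $\zeta_w(u)$.

We claim that $z_w/\Delta$ is regular. The sum of the filtrations of the $\rho(\delta_i)$ is a flag of type $\hat P$. It is independent of $u$ and stable under $\rho_u$, including the monodromy. As $r_-$ is $\hat P$-stable, it defines a Weil-Deligne subrepresentation $V_u^-\subset V_u$. The semisimplification of $V_u^-$ is the one attached to $\sigma_w(u)$ and $r_-\otimes\eta$. Since $\gamma$ depends only on the semisimplification,
\begin{equation}
\frac{z_w(u)}{\Delta(u)}=\frac{(Q'_-)_w(u)}{(Q_-)_w(u)\,L(\half,V_u)}=(\text{unit})\cdot\frac{L(\half,V_u^-)}{L(\half,V_u)}\cdot\frac{1}{L(\half,(V_u^-)^\vee)}.
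\end{equation}
The ratio of L-factors is regular because $V_u^-$ is a subrepresentation. This proves the claim.

Next we pass from eigenvalues to operators. Let $\mathcal{C}$ be the set of $u$ for which two different $\sigma_w(u)$ have the same central character. On the $j$-th block this character depends on $u$ through $\sum_im_{ij}u_i$, and $\sum_im_{ij}$ is independent of $w$. So $\mathcal{C}$ is a proper closed algebraic subset of the torus of the $q^{-u_i}$, and it is stable under $u\mapsto u+(x,\dots,x)$.

Let $u_0\notin\mathcal{C}$, and choose $\zeta\in\fz(M)$ with the $\zeta_w(u_0)$ distinct. For $u$ near $u_0$, $(I_u)_N$ is the direct sum of the $\sigma_w(u)$. Lemma 4.1 gives
$$I_u(h_z)=\sum_wz_w(u)\,I_u(h_1)\prod_{w'\ne w}\frac{I_u(h_\zeta)-\zeta_{w'}(u)}{\zeta_w(u)-\zeta_{w'}(u)}.$$
Hence $I_u(h_z)/\Delta(u)$ has no pole outside $\mathcal{C}$. An irreducible component of its polar divisor would therefore be a component of $\mathcal{C}$, and so would contain a line $u+(x,\dots,x)$. But $\Delta$ vanishes identically on no such line. So there are no poles.
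\end{proof}

\begin{proof}(\textbf{Proof of Theorem 1.2})
We have shown that $\cF$ is unitary and that $\cH\subset\cS_{r,\eta}$. By Proposition 3.3, $\cS_{r,\eta}$ does not depend on $\psi$. The inversion formula of Proposition 3.2 then gives $\cF\cS_{r,\eta}=\cS_{r,\eta^\vee}$. This proves (1).

Let $\pi$ be irreducible and $V=V(\pi)$. Let $f=Q^{-1}h\in\cS_{r,\eta}$, with $h$ bi-invariant under $K$. Then $f=\sum_j\beta^{*j}*h$, where $\beta=(1-Q)*e_K\in\cH$ is supported in $\{\nu<1\}$. A matrix coefficient of $\pi$ is bounded by a multiple of $\|g\|^A$, for some $A$ and a submultiplicative height $\|\cdot\|$. For large $x$, the $L^1$-norm of $\beta$ with weight $\|g\|^A\nu(g)^x$ is less than $1$. This gives absolute convergence for $\re s\gg0$.

Realize $\pi$ as a quotient of $I_u$ with $V_u=V$. By (3.2), $Z(s,f,\varphi)/L(s,V)$ lies in $\C[\tau^{\pm1}]$, and
\begin{equation}
\frac{Z(1-s,\cF f,\varphi^\vee)}{L(1-s,V^\vee)}=\epsilon(s,V,\psi)\frac{Z(s,f,\varphi)}{L(s,V)}.
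\end{equation}
The space $\cS_{r,\eta}$ is stable under translations, so the quotients $Z(s,f,\varphi)/L(s,V)$ span an ideal of $\C[\tau^{\pm1}]$. We must show that they have no common zero $s_0$.

By the Langlands classification, $\pi$ embeds in $\pi_1\nu^{x_1}\times\cdots\times\pi_k\nu^{x_k}$, with $\pi_j$ irreducible tempered and $x_1<\cdots<x_k$ real. We have $\rho(\pi)=\bigoplus\rho(\pi_j)|\cdot|^{x_j}$. For the corresponding $P=MN$, the module $\pi_N$ has the quotient $\sigma=\bigotimes\pi_j\nu^{x_j}$. Take $K$ with $\sigma^{K\cap M}\ne0$.

Decompose $r=\bigoplus_{\mu\in\mathbb{Z}^k}r_\mu$ under the center of $\hat M$, and let
$$r_-=\bigoplus_{\re s_0+\langle\mu,x\rangle<\frac12}r_\mu.$$
The Lie algebra of $\hat N$ lowers $\langle\mu,x\rangle$, because the $x_j$ increase. So $r_-$ is $\hat P$-stable. By Lemma 4.2 and Proposition 3.3, the function $f=Q^{-1}h_z$ with $z=Q'_-Q_+$ lies in $\cS_{r,\eta}$.

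Since $\rho(\pi)$ takes values in $\hat M$, we have $V=V^-\oplus V^+$ according to $r_\pm$. By Lemma 4.1 and the computation (4.1), the operator $Z(s,f,\pi)/L(s,V)$ on $\pi^K$ has, for generic $s$, the eigenvalue
$$\frac{z(\sigma_s)}{Q(\pi_s)L(s,V)}=\frac{\text{unit}}{L(s,V^+)\,L(1-s,(V^-)^\vee)}.$$
The summand of $V$ attached to $r_\mu$ is a tempered representation twisted by $|\cdot|^{\langle\mu,x\rangle}$. By the choice of $r_-$, neither L-factor in the last denominator has a pole at $s_0$. So the operator has a non-zero eigenvalue at $s_0$, and $s_0$ is not a common zero.

Thus $L(s,\pi,r\otimes\eta)=L(s,V)$. Applying this also to $(\pi^\vee,\eta^\vee)$, we see that (4.2) is (2.3) with the Artin $\epsilon$-factor.
\end{proof}

\begin{proof}(\textbf{Proof of Theorem 1.1})
By Proposition 3.1, this is the case $r=\Sym^2$ or $\wedge^2$ of Theorem 1.2.
\end{proof}

It remains to establish Proposition 3.1. From now on $r$ is $\Sym^2$ or $\wedge^2$, and $\eta$ is a character.

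\section{PREPARATIONS FOR THE EQUALITY OF KERNELS}

In this section $G=\GL_n(F)$. We will recognize the inner integral in (2.1) as a local coefficient, and the outer integral as a Fourier inversion.

\subsection{THE STRUCTURE OF $\GSpin$}
Let $H$ be the split group $\GSpin_{2n}$ if $r=\wedge^2$, and $\GSpin_{2n+1}$ if $r=\Sym^2$. We realize it in the Clifford algebra with generators $e_1,\dots,e_n,e_1^*,\dots,e_n^*$, together with $e_0$ in the second case. The relations are $e_i^2=e_i^{*2}=0$ and $e_ie_i^*+e_i^*e_i=1$ for $i\ge1$, and $e_0^2=1$. All other pairs anticommute. We fix the simple root vectors
$$\sx_i=e_ie_{i+1}^*,\qquad\sx_{-i}=e_{i+1}e_i^*\qquad(i<n),$$
$$(\sx_n,\sx_{-n})=(e_{n-1}e_n,\,e_n^*e_{n-1}^*)\ \text{ for }\wedge^2,\qquad(\sx_n,\sx_{-n})=(e_ne_0,\,e_0e_n^*)\ \text{ for }\Sym^2.$$
They determine a maximal unipotent subgroup $U_H$ and a generic character $\psi$ of $U_H$.

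The group $H$ acts by conjugation on the span of the generators. It also acts on an exterior algebra, with $e_i$ acting by multiplication and $e_i^*$ by contraction. For $\wedge^2$ we use the exterior algebra on $e_1,\dots,e_n$. For $\Sym^2$ we use the one on $e_1,\dots,e_{n+1}$, with $e_0=e_{n+1}+e_{n+1}^*$. We write monomials in increasing order. The monomial $\omega$ of top degree is a highest weight vector.

Let $P=MN$ be the Siegel parabolic subgroup and $\bar N$ the opposite radical. We identify $M$ with $\GL_n\times\GL_1$ by $m\mapsto(g,a)$, where $g$ is the action on $\langle e_1,\dots,e_n\rangle$ and $m\omega=a\omega$. On the derived group of $H$ we have $\det g=a^2$ and $\delta_P^{1/2}=|a|^c$. We identify $Y$ with $N$ by
$$y=\prod_{i<j}(1+X_{ij}e_ie_j)\cdot\Big(1+\sum_iv_ie_ie_0\Big),$$
omitting the last factor for $\wedge^2$. Then $\psi(y)=\psi(b(y))$, and $dy$ is the product of the self-dual measures on the root groups.

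Let $U_{H,k}$ be the compact open subgroup of $U_H$ in which the coordinate of a root of height $h$ is bounded by $q^{kh}$. These groups increase with $k$ and exhaust $U_H$. We have $U_{H,k}=(U_{H,k}\cap M)Y_k$.

\subsection{A BRUHAT DECOMPOSITION}
Let $\dot s_i$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ under the map $\mathrm{SL}_2\to H$ given by $\sx_{\pm i}$. Let $w_H$ and $w_M$ be the long Weyl group elements, and $w_Hw_M=s_{i_1}\cdots s_{i_j}$ a reduced decomposition. Put
$$\dot w=\dot s_{i_1}\cdots\dot s_{i_j},\qquad\bar w=\dot s_{i_1}^{-1}\cdots\dot s_{i_j}^{-1}.$$
Thus $\dot w$ and $\bar w^{-1}$ are the Langlands-Shelstad representatives of $w_Hw_M$ and of its inverse. Both $\dot w$ and $\bar w$ carry the simple root vectors of $M$ to simple root vectors. So $\bar w^{-1}\dot w$ is central in $M$.

For $y\in U_H$ with $y\bar w\in\bar NMN$, define $m(y)\in M$ by $y\bar w\in\bar N\,m(y)\,N$. Note that $m(uy)=u\,m(y)$ for $u\in U_H\cap M=U_n$.

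\begin{lemma}
For $y\in N$, $m(y)$ is defined exactly when $a(y)\ne0$. In that case $m(y)=(g(y),a(y))$.
\end{lemma}
\begin{proof}
The identities below are defined over $\mathbb{Z}$, so we may compute over $\mathbb{Q}$. If $\xi$ is an extremal vector whose weight pairs to $j\ge0$ with the $i$-th simple coroot, then $\dot s_i^{-1}\xi=\sx_{-i}^j\xi/j!$. So $\bar w$ acts on a highest weight vector as a positive multiple of a product of the $\sx_{-i}$.

On the exterior algebra the $\sx_{-i}$ have non-negative entries in the monomial basis. Hence $\bar w\omega$ is the monomial of lowest weight whose degree has the parity of $\deg\omega$. It is $1$ if $\deg\omega$ is even. Otherwise it is $e_n$ for $\wedge^2$ and $e_{n+1}$ for $\Sym^2$. In each case the coefficient of $\omega$ in $y\bar w\omega$ is the Pfaffian $a(y)$. The cell $\bar NMN$ is the set where this coefficient is non-zero, and there the coefficient is the $\GL_1$-component.

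In the conjugation action we have $\sx_{-i}e_i=e_{i+1}$ and $\sx_{-i}e_{i+1}^*=-e_i^*$ for $i<n$. For $\wedge^2$ we have $\sx_{-n}e_{n-1}=e_n^*$ and $\sx_{-n}e_n=-e_{n-1}^*$. For $\Sym^2$ we have $\sx_{-n}^2e_n=-2e_n^*$. These formulas determine $\bar we_1$. They then determine $\bar we_2,\dots,\bar we_n$, since $\bar w$ carries each $\sx_{-j}$ with $j<n$ to some $\sx_{-j'}$. We find
$$\bar we_j=(-1)^{j-1}e^*_{n+1-j}\ \text{ for }\wedge^2,\qquad\bar we_j=(-1)^je^*_{n+1-j}\ \text{ for }\Sym^2,$$
except that $\bar we_1=e_n$ for $\wedge^2$ with $n$ odd.

Finally $y$ fixes $e_1,\dots,e_n$, and the component of $ye_j^*$ in their span is $\sum_i(X_{ij}-v_iv_j)e_i$. So the upper left $n\times n$ block of $y\bar w$ is $g(y)$.
\end{proof}

\subsection{LOCAL COEFFICIENTS}
Let $\pi$ be an irreducible generic representation of $G$, and $\lambda$ a Whittaker functional for $\psi^{-1}$. Define a representation of $M$ by
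$$\sigma(g,a)=\pi(g)\eta(a)^{-1}|a|^s.$$
Up to a character of $H$, which does not affect local coefficients, this is the inducing representation of [29] for the character $\eta^{-1}$. Let $P'=M'N'$ be the standard parabolic subgroup with $M'=\dot wM\dot w^{-1}$. For $f\in\Ind_P^H\sigma$ and $f'\in\Ind_{P'}^H\dot w\sigma$ put
$$Af(h)=\int_{N'}f(\dot w^{-1}xh)\,dx,$$
$$\Omega(f)=\int_{N'}\lambda(f(\dot w^{-1}x))\psi(x)\,dx,\qquad\Omega'(f')=\int_N\lambda(f'(\bar wy))\psi(y)\,dy.$$
The first integral converges for $\re s\gg0$. The other two define the Whittaker functionals on functions supported in the open cell, and these extend uniquely.

By Theorem 3.5 of [26], the ratio $\Omega/(\Omega'\circ A)$ is the Langlands-Shahidi factor $\gamma(s,\pi,r\otimes\eta^{-1},\psi^{-1})$. By Theorem 1.1 of [29], or by [10] in positive characteristic, it equals $\gamma(s,r\circ\rho(\pi)\otimes\eta^{-1},\psi^{-1})$. Hence
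\begin{equation}
\Omega'\circ A=\gamma(1-s,V(\pi^\vee),\psi)\,\Omega.
\end{equation}
We have followed the normalization in Appendix A of [1]. Other choices of representatives change the ratio by a value of the central character of $\sigma$. So the normalization can be checked on principal series. There $\Omega'\circ A/\Omega$ is a product of the $\mathrm{SL}_2$-factors $\mathrm{p.v.}\int_F\chi(x)\psi(x)|x|^{-1}dx=\gamma(1,\chi^{-1},\psi)$, as (5.1) requires.

We need a uniform version of a lemma of Casselman and Shalika [6].

\begin{lemma}
Let $K_H$ be a compact open subgroup of $H$. There is a $k_0$, independent of $\pi$ and $s$, such that
$$\Omega'(f')=\int_{Y_k}\lambda(f'(\bar wy))\psi(y)\,dy$$
for all $k\ge k_0$ and all $K_H$-fixed $f'$.
\end{lemma}
\begin{proof}
Let $f'_k$ be the average of $\psi(u)f'(\cdot\,u)$ over $u\in U_{H,k}$. It is fixed by an open subgroup which depends only on $K_H$ and $k$. Suppose that $f'_k$ vanishes on the boundary of a cell $P'wU_H$. Then its support in that cell lies in $P'wU_{H,k'}$, for some $k'\ge k$ depending only on $K_H$ and $k$. So the support of $f'_j$ in the cell lies in $P'wU_{H,j}$ for all $j\ge k'$.

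If the cell is not open, then $w$ conjugates some simple root group into $N'$ [6]. Once $\psi$ is non-trivial on the intersection of this root group with $U_{H,j}$, we get $f'_j(w)=0$. So $f'_j$ vanishes on the cell. By induction over the cells, $f'_k$ is supported in $P'\bar wU_{H,k}=P'\bar wY_k$ for all $k\ge k_0$. The formula follows from $\Omega'(f')=\Omega'(f'_k)$.
\end{proof}

\begin{proposition}(\textbf{The kernel on Whittaker models})
Let $K$ be a compact open subgroup of $G$. There is a $k_0$ with the following property. For every irreducible generic $\pi$, every $K$-fixed $W$ in its $\psi^{-1}$-Whittaker model, every $l$ and every $k\ge k_0$,
\begin{equation}
\int_{y\in Y_k,\ g(y)\in G_l}W(g(y))\frac{|a(y)|^{\frac12-c}}{\eta(a(y))}\psi(b(y))\,dy=\Jar_l(\pi)\,W(1).
\end{equation}
\end{proposition}
\begin{proof}
Write $W(g)=\lambda(\pi(g)\xi)$. Choose $K_H$ with an Iwahori decomposition relative to $P'$. We take it so small that $\dot w^{-1}(K_H\cap M')\dot w\subset K\times(\mathcal{O}_F^\times\cap\ker\eta)$, and that $C=K_H\cap N'$ lies in $U_{H,0}\cap\ker\psi$. Let $f$ be supported on $P\dot w^{-1}K_H=P\dot w^{-1}C$, with
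$$f(p\dot w^{-1}x')=\delta_P^{1/2}(p)\sigma(p)\xi\qquad(p\in P,\ x'\in C).$$
Then $f$ and $Af$ are $K_H$-fixed, and $\Omega(f)=\vol(C)W(1)$. By Lemma 5.2, for $k\ge k_0\ge0$ and $\re s\gg0$,
$$\Omega'(Af)=\int_{Y_k}\int_{N'}\lambda\big(f(\dot w^{-1}x\bar wy)\big)\psi(y)\,dx\,dy.$$
Here we write $\dot w^{-1}x\bar wy=p\dot w^{-1}x'$, and sum the inner integral according to the value of $\delta_P(p)$. This justifies taking $\lambda$ inside. Indeed, each term is an integral over a compact set, and all the terms lie in one finite dimensional space of fixed vectors of $\sigma$.

We now use $x'$ as the variable in place of $x$. Both are coordinates on $P\backslash H$, and the invariance of the integral over $P\backslash H$ gives $dx=\delta_P(p)^{-1}dx'$. With $\zeta=\bar w^{-1}\dot w$ we have
$$yx'^{-1}\bar w=(\bar w^{-1}x^{-1}\bar w)\,\zeta p\zeta^{-1}.$$
The first factor lies in $\bar N$, and $\zeta$ is central in $M$. So the Levi component of $p$ is $m(yx'^{-1})$. Therefore
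$$\Omega'(Af)=\int_C\int_{Y_k}\Psi(yx'^{-1})\,dy\,dx',\qquad\Psi(y)=\delta_P^{-1/2}(m(y))\,\lambda(\sigma(m(y))\xi)\,\psi(y).$$

The function $\Psi$ on $U_H$ is left invariant under $U_H\cap M$. So the integral over $Y_k$ is an integral over $(U_{H,k}\cap M)\backslash U_{H,k}$, and it does not depend on $x'\in U_{H,k}$. By (5.1) and Lemma 5.1,
$$\gamma(1-s,V(\pi^\vee),\psi)W(1)=\int_{Y_k}W(g(y))\frac{|a(y)|^{s-c}}{\eta(a(y))}\psi(b(y))\,dy,$$
summed according to $|a(y)|$. If $g(y)\in G_l$, then $|a(y)|^{s-\frac12}=\tau^l$. Comparing coefficients with (3.1) gives (5.2).
\end{proof}

\subsection{FOURIER INVERSION ON THE MIRABOLIC SUBGROUP}
Formulas of the following kind are known; see for instance [3]. We include a proof, since we need the exact constant.

\begin{lemma}
For $\phi\in C_c^\infty(G)$ we have
$$\phi(1)=\int_{U_{n-1}\backslash\GL_{n-1}(F)}\Big(\int_{U_n}\phi(p^{-1}up)\psi(u)\,du\Big)dp,$$
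and the outer integral converges absolutely.
\end{lemma}
\begin{proof}
Let $P_n$ be the group of matrices $p=\left(\begin{smallmatrix}h&b\\0&1\end{smallmatrix}\right)$, with right Haar measure $dp=db\,dh$. The left Haar measure is $|\det p|^{-1}dp$. Only the restriction of $\phi$ to $P_n$ matters. For $\phi\in C_c^\infty(P_n)$ put $B_\phi(x,y)=\int_{U_n}\phi(x^{-1}uy)\psi(u)\,du$. We claim that
\begin{equation}
\iint_{(U_n\backslash P_n)^2}|B_\phi(x,y)|^2\,\frac{dx\,dy}{|\det x|}=\int_{P_n}|\phi|^2\,dp.
\end{equation}
Replacing $\phi$ by $\bar\phi^\vee$ gives an equivalent second form of (5.3). It has $|\det y|$ in place of $|\det x|$, and $|\det p|^{-1}dp$ in place of $dp$.

The case $n=1$ is trivial. In general, for a row $\xi\in F^{n-1}$ put $\hat\phi(\xi,h)=\int\phi\left(\begin{smallmatrix}h&b\\0&1\end{smallmatrix}\right)\psi(\xi b)\,db$. For $\xi\ne0$ choose $g_\xi\in\GL_{n-1}(F)$ with last row $\xi$. Write $x,y\in\GL_{n-1}(F)$ as $x=x'g_\xi$ and $y=y'g_{\xi'}$, with $x',y'\in P_{n-1}$. Then $dx=|\det x|^{-1}dx'\,d\xi$, and likewise for $y$. Moreover
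$$B_\phi(x,y)=|\det x|\,B_{\phi'}(x',y'),\qquad\phi'(p)=\hat\phi(\xi,g_\xi^{-1}pg_{\xi'}).$$
By the second form of (5.3) for $n-1$, the left side of (5.3) equals $\iint|\hat\phi(\xi,h)|^2\,dh\,d\xi$. The Plancherel formula on $F^{n-1}$ now proves the claim.

Let $e$ be the characteristic function of a compact open subgroup of $P_n$ which fixes $\phi$ on the right, divided by its volume. Unfolding gives
$$\int_{U_n\backslash P_n}B_\phi(x,y)\overline{B_e(x,y)}\,dy=|\det x|\,B_\phi(x,x).$$
So the polarization of (5.3) reads $\int B_\phi(x,x)\,dx=\phi(1)$. Absolute convergence follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{EQUALITY OF KERNELS}

Let $R$ denote the action by right translation. For $z\in\fz(G)$ and $f\in\cH$, the value of the distribution $z$ on $f$ is $(R(z)f)(1)$.

\begin{proof}(\textbf{Proof of Proposition 3.1})
First let $G=\GL_n(F)$. Let $\mathcal{W}$ be the smooth representation induced from the character $\psi^{-1}$ of $U_n$. Fix $K$, $l$ and $k\ge k_0$ as in Proposition 5.3. On $\mathcal{W}^K$, consider the difference between the left side of (5.2) and $(R(\Jar_l)W)(1)$. It has the form $W\mapsto\int_GW(g)h(g)\,dg$, for some right $K$-invariant $h\in\cH$.

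By Proposition 5.3, this integral vanishes on the Whittaker model of every irreducible generic representation. A smooth $(U_n,\psi)$-equivariant function with compact support modulo $U_n$ is zero if it pairs to zero with all these models ([18], \S3). Hence $\int_{U_n}h(ug)\psi(u)^{-1}du=0$ for all $g$, and the difference vanishes on all of $\mathcal{W}^K$.

Let $f\in\cH$. We may assume that $f$ is supported on one $G_l$. Then $W_{f,p}\in\mathcal{W}$ is supported on $G_l$ too. So the limit in (2.1) is stationary, with value $(R(\Jar_l)W_{f,p})(1)$. Put $\phi=R(\Jar_l)f\in\cH$. The Bernstein center commutes with $G$-maps and with conjugation by $p$, so this value is $W_{\phi,p}(1)$. By Lemma 5.4 the outer integral in (2.1) converges absolutely, and
$$J(f)=\phi(1)=\Jar(f).$$

Now let $D\ne F$. We use two facts about transfer.

(a) $f^*$ is a transfer of $f$ if and only if the following holds for every family $I_u^*$ of $\GL_n(F)$ ([9], [19]). If $I_u^*$ corresponds to a family $I_u$ of $G$ under the Jacquet-Langlands correspondence, then $\tr I_u^*(f^*)=(-1)^{n-m}\tr I_u(f)$. Otherwise $\tr I_u^*(f^*)=0$.

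(b) If $f^*$ is a transfer of $f$, then $f^*(1)=(-1)^{n-m}f(1)$ ([20], \S3).

Applying $R(\Jar_l)$ to $f$ multiplies $I_u(f)$ by the scalar $\Gamma_{-l}(I_u)$. This scalar depends only on $\rho_u$, so it is the same for $I_u$ and $I_u^*$. By (a), $R(\Jar_l)f^*$ is a transfer of $R(\Jar_l)f$. By (b) and the split case,
$$\Jar(f)=(-1)^{n-m}\Jar(f^*)=(-1)^{n-m}J(f^*).$$
So (2.2) does not depend on the choice of $f^*$, and $J=\Jar$ on $G$. This also completes the proof of Theorem 1.1.
\end{proof}

\section{REFERENCES}

[1] H. Atobe, W.T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S.W. Shin, ``Local intertwining relations and co-tempered $A$-parameters of classical groups'', arXiv:2410.13504.

[2] J. Bernstein, ``Le centre de Bernstein'' (r\'edig\'e par P. Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, pp. 1--32.

[3] R. Beuzart-Plessis, ``Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups'', Invent. Math. 225 (2021).

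[4] A. Braverman, D. Kazhdan, ``$\gamma$-functions of representations and lifting'', Geom. Funct. Anal., Special Volume (2000), pp. 237--278.

[5] C.J. Bushnell, ``Representations of reductive $p$-adic groups: localization of Hecke algebras and applications'', J. London Math. Soc. 63 (2001), pp. 364--386.

[6] W. Casselman, J. Shalika, ``The unramified principal series of $p$-adic groups II. The Whittaker function'', Compositio Math. 41 (1980), pp. 207--231.

[7] J.W. Cogdell, F. Shahidi, T.-L. Tsai, ``Local Langlands correspondence for $\GL_n$ and the exterior and symmetric square $\varepsilon$-factors'', Duke Math. J. 166 (2017), pp. 2053--2132.

[8] P. Deligne, ``Les constantes des \'equations fonctionnelles des fonctions L'', Lecture Notes in Math. 349, Springer, 1973, pp. 501--597.

[9] P. Deligne, D. Kazhdan, M.-F. Vign\'eras, ``Repr\'esentations des alg\`ebres centrales simples $p$-adiques'', in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, pp. 33--117.

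[10] R. Ganapathy, L. Lomel\'i, ``On twisted exterior and symmetric square $\gamma$-factors'', Ann. Inst. Fourier 65 (2015), pp. 1105--1132.

[11] J.R. Getz et al., ``The $\rho$-Fourier transform'', preprint, 2025.

[12] J. Girsch, R. Kurinczuk, ``Langlands-Shahidi gamma factors and local transfer in families'', arXiv:2610.31615.

[13] R. Godement, H. Jacquet, ``Zeta functions of simple algebras'', Lecture Notes in Math. 260, Springer, 1972.

[14] M. Harris, R. Taylor, ``The geometry and cohomology of some simple Shimura varieties'', Ann. of Math. Studies 151, Princeton University Press, 2001.

[15] G. Henniart, ``Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique'', Invent. Math. 139 (2000), pp. 439--455.

[16] G. Henniart, ``Correspondance de Langlands et facteurs $\varepsilon$ des carr\'es ext\'erieur et sym\'etrique'', Ann. Fac. Sci. Toulouse Math. 32 (2023), pp. 639--653.

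[17] H. Jacquet, ``Principal L-functions of the linear group'', Proc. Sympos. Pure Math. 33, Part 2, AMS, 1979, pp. 63--86.

[18] H. Jacquet, I.I. Piatetski-Shapiro, J. Shalika, ``Conducteur des repr\'esentations du groupe lin\'eaire'', Math. Ann. 256 (1981), pp. 199--214.

[19] D. Kazhdan, ``Cuspidal geometry of $p$-adic groups'', J. Analyse Math. 47 (1986), pp. 1--36.

[20] R. Kottwitz, ``Tamagawa numbers'', Ann. of Math. 127 (1988), pp. 629--646.

[21] L. Lafforgue, ``Noyaux du transfert automorphe de Langlands et formules de Poisson non lin\'eaires'', Jpn. J. Math. 9 (2014), pp. 1--68.

[22] G. Laumon, M. Rapoport, U. Stuhler, ``$\mathcal{D}$-elliptic sheaves and the Langlands correspondence'', Invent. Math. 113 (1993), pp. 217--338.

[23] Z. Luo, B.C. Ng\^o, ``Nonabelian Fourier kernels on $\mathrm{SL}_2$ and $\GL_2$'', preprint, 2024.

[24] B.C. Ng\^o, ``Hankel transform, Langlands functoriality and functional equation of automorphic L-functions'', Jpn. J. Math. 15 (2020), pp. 121--167.

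[25] R. Raghunathan, ``On the exterior square $\varepsilon$-factors of $\GL_n$'', arXiv:2607.04908.

[26] F. Shahidi, ``A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups'', Ann. of Math. 132 (1990), pp. 273--330.

[27] F. Shahidi, ``Local coefficients as Mellin transforms of Bessel functions: towards a general stability'', Int. Math. Res. Not. 2002, no. 39, pp. 2075--2119.

[28] F. Shahidi, ``On generalized Fourier transforms for standard L-functions'' (with an appendix by W.-W. Li), arXiv:1710.06841.

[29] D. She, ``Local Langlands correspondence for the twisted exterior and symmetric square $\epsilon$-factors of $\GL_n$'', arXiv preprint, October 2019.

[30] M. Tadi\'c, ``Induced representations of $\GL(n,A)$ for $p$-adic division algebras $A$'', J. Reine Angew. Math. 405 (1990), pp. 48--77.

[31] J.-L. Waldspurger, ``La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)'', J. Inst. Math. Jussieu 2 (2003), pp. 235--333.

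[32] S. Yamana, ``Local symmetric square L-factors of representations of general linear groups'', Pacific J. Math. 286 (2017), pp. 215--256.

\end{document}
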